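\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fW}{\mathfrak W}
\newcommand{\brho}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
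\newcommand{\matr}[4]{\begin{pmatrix}{#1}&{#2}\\ {#3}&{#4}\end{pmatrix}}
\newcommand{\smatr}[4]{\bigl(\begin{smallmatrix}{#1}&{#2}\\ {#3}&{#4}\end{smallmatrix}\bigr)}

\begin{document}

\title[The Breuil--M\'ezard multiplicities]{The Breuil--M\'ezard multiplicities of two-dimensional residual representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd and let $K$ be an unramified extension of $\Qp$. We give a closed formula for the Breuil--M\'ezard multiplicity of every Serre weight at every two-dimensional mod $p$ representation of $G_K$, with no genericity assumption. It follows that the multiplicities of irreducible representations are all $0$ or $1$ if and only if $[K:\Qp]\le 2$. For ramified $K$ we compute the multiplicities of the generic weights, at all representations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

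\begin{itemize}
\item $p$ is an odd prime and $\F=\overline{\F}_p$.

\item $K/\Qp$ is a finite extension with residue field $k$, residue degree $f$ and ramification index $e$. Its absolute Galois group is $G_K$, with inertia subgroup $I_K$. The field $K_\infty$ is obtained by adjoining compatible $p$-power roots of a uniformizer.

\item $\epsilon$ is the cyclotomic character, of Hodge--Tate weight $1$, and $\omega$ is its reduction.

\item The embeddings $\kappa_i:k\to\F$, $i\in\Z/f$, satisfy $\kappa_{i+1}^p=\kappa_i$, and $\omega_i$ is the fundamental character of $I_K$ attached to $\kappa_i$. The fundamental characters $\omega'_j$, $j\in\Z/2f$, of level $2f$ satisfy $(\omega'_{j+1})^p=\omega'_j$ and $\omega'_j\omega'_{j+f}=\omega_j$.

\item For $h=(h_i)_{i\in\Z/f}$ with $1\le h_i\le p$, we put $\sigma_h=\bigotimes_i(\Sym^{h_i-1}k^2\otimes_{k,\kappa_i}\F)$. The constant tuple with value $n$ is written $\underline n$. Thus $\sigma_{\underline1}$ is trivial and $\sigma_{\underline p}$ is the Steinberg representation.

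\item $\mult(R)$ is the Hilbert--Samuel multiplicity of a noetherian local ring $R$. The multiplicity $\mult(\cZ,x)$ of an algebraic stack of finite type over $\F$ at an $\F$-point is computed on any smooth chart.
\end{itemize}

\section{Introduction}

Fix a continuous representation $\brho:G_K\to\GL_2(\F)$. Two objects are attached to an inertial type $\tau$:
\begin{enumerate}
\item[-] the framed deformation ring $R^\tau(\brho)$ of potentially crystalline lifts of $\brho$ with type $\tau$ and all labelled Hodge--Tate weights equal to $\{0,1\}$, over a large coefficient ring with uniformizer $\varpi$;
\item[-] the representation $\sigma^{\rm cr}(\tau)$ of $\GL_2(\cO_K)$ given by the inertial local Langlands correspondence.
\end{enumerate}
For a Serre weight $\sigma$, that is, an irreducible $\F$-representation of $\GL_2(k)$, let $a_\sigma(\tau)$ be the number of times $\sigma$ occurs in the reduction of $\sigma^{\rm cr}(\tau)$.

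\begin{theorem}[Gee--Kisin, \cite{GK}]\label{GK}
There are unique integers $\mu_\sigma(\brho)\ge0$ such that, for all $\tau$,
\begin{equation}\label{BM}
\mult(R^\tau(\brho)/\varpi)=\sum_\sigma a_\sigma(\tau)\mu_\sigma(\brho).
\end{equation}
\end{theorem}

The Breuil--M\'ezard conjecture \cite{BM}, \cite{KiICM} predicts that the same integers govern the potentially semi-stable deformation rings of all regular weights. For $K=\Qp$ and $p\ge5$ it was proved by Kisin \cite{KiFM}, Pa\v{s}k\={u}nas \cite{Pa} and Hu--Tan \cite{HT}, and the integers are known: they are $0$, $1$ or $2$, apart from a value $4$ at scalar $\brho$, found by Sander \cite{Sa}.

For general $K$, the set of $\sigma$ with $\mu_\sigma(\brho)\ne0$ is the explicit set of Serre weights of $\brho$, by \cite{GK} and the work of Gee--Liu--Savitt \cite{GLS1}, \cite{GLS2}. The values are less well understood. Caruso--David--M\'ezard \cite{CDM} tested an expectation going back to Kisin \cite{KiICM}, that they are $0$ or $1$ when $K$ is unramified and $\brho$ is irreducible, and confirmed it in almost all cases with $f=2$. Caraiani--Emerton--Gee--Savitt \cite{CEGS2} identified $\mu_\sigma(\brho)$, for non-Steinberg $\sigma$, with the multiplicity at $\brho$ of a component of a moduli stack. For unramified $K$ and $p>3$, Kansal--Savoie \cite{KS} determined which components are singular, and their singular loci.

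Here we compute the integers themselves. Since $\mu_\sigma(\brho)$ is unchanged when $\sigma$ and $\brho$ are twisted simultaneously, we only consider $\sigma=\sigma_h$. A \emph{string} of $h$ is an interval $S=\{a,a+1,\dots,b\}\subset\Z/f$, with $2\le|S|\le f$, such that
\[(h_a,\dots,h_b)=(1,p-1,\dots,p-1,p).\]
Distinct strings are disjoint. If $\mu_{\sigma_h}(\brho)\neq0$, the \'etale $\varphi$-module of $\brho$ has partial Frobenius matrices of the form
\begin{equation}\label{presentation}
N_i\matr100{u^{h_i}},\qquad N_i\in \mathrm M_2(\F[[u]]),\quad \det N_i\in u^{e-1}\F[[u]]^\times;
\end{equation}
see \S\ref{recall}. When $e=1$, we call $S$ \emph{active} if
\begin{equation}\label{active}
(N_a)_{11}\equiv0\pmod u,\qquad (N_i)_{12}\equiv 0\pmod u\quad\text{for all }i\in S\setminus\{a,b\}.
\end{equation}
We will see that this condition depends only on $\brho$ and $h$.

\begin{theorem}[\S\S\ref{nonSt}, \ref{St}]\label{main}
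Assume that $K/\Qp$ is unramified.

(i) If $h\ne\underline{p-1},\underline p$ and $\mu_{\sigma_h}(\brho)\neq0$, then
\[\mu_{\sigma_h}(\brho)=\prod_{S\ \mathrm{active}}2(|S|-1).\]

(ii) If $h=\underline{p-1}$ and $\mu_{\sigma_h}(\brho)\neq0$, then
\[\mu_{\sigma_h}(\brho)=\begin{cases}1&\text{if $\brho$ is ramified,}\\ 2&\text{if $\brho$ is unramified and not scalar,}\\ 2f+2&\text{if $\brho$ is unramified and scalar.}\end{cases}\]

(iii) If $\brho\cong\smatr{\chi\omega}*0\chi$ with $\chi$ unramified, split or not, then $\mu_{\sigma_{\underline p}}(\brho)=\mu_{\sigma_{\underline1}}(\brho)+1$. For all other $\brho$, we have $\mu_{\sigma_{\underline p}}(\brho)=\mu_{\sigma_{\underline1}}(\brho)$.
\end{theorem}

Part (iii) follows quickly from known results and is included for completeness. Together with (\ref{BM}), the theorem gives the multiplicity of every potentially Barsotti--Tate deformation ring over an unramified field, for tame and wild types alike.

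For semisimple $\brho$ the active strings can be read off from inertia. Recall that for such $\brho$, with $e=1$, we have $\mu_{\sigma_h}(\brho)\ne0$ exactly when
\begin{equation}\label{inertia}
\brho|_{I_K}\cong\prod_{i\in J}\omega_i^{h_i}\oplus\prod_{i\notin J}\omega_i^{h_i},\qquad\text{resp.}\qquad
\brho|_{I_K}\cong\prod_{j\in J}(\omega'_j)^{h_j}\oplus\prod_{j\notin J}(\omega'_j)^{h_j}.
\end{equation}
Here $J$ is a subset of $\Z/f$ if $\brho$ is split, resp.\ a subset of $\Z/2f$ mapping bijectively to $\Z/f$ if $\brho$ is irreducible. In the second case we lift each string to an interval of $\Z/2f$.

\begin{corollary}\label{ss}
Assume that $K/\Qp$ is unramified.

(i) For semisimple $\brho$ as in (\ref{inertia}), a string $S=\{a,\dots,b\}$ is active if and only if $J\cap S$ is $\{a\}$ or $S\setminus\{a\}$.

(ii) If $f\le2$, then $\mu_\sigma(\brho)\le1$ for all $\sigma$ and all irreducible $\brho$. If $f\ge3$, each of $2,4,6,\dots,2f-4$ occurs as $\mu_\sigma(\brho)$ with $\brho$ irreducible.
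\end{corollary}

Ramification is a second source of multiplicity, and it is already visible for generic weights.

\begin{theorem}[\S\ref{ramified}]\label{mainram}
Let $K$ be arbitrary. Assume that $e\le h_i\le p-1-e$ for all $i$ and that $\mu_{\sigma_h}(\brho)\ne0$. Let $u^{b_i}$ be the largest power of $u$ dividing the matrix $N_i$ in (\ref{presentation}). Then
\[\mu_{\sigma_h}(\brho)=2^{\sum_ib_i}.\]
\end{theorem}

These results have two limitations. They determine the constants in the Breuil--M\'ezard conjecture, but they do not prove the conjecture in any new Hodge--Tate weights. Also, for ramified $K$ the weights outside the range of Theorem \ref{mainram} remain open, and that range is empty if $2e>p-1$.

Let us describe the proof. We resolve the component attached to $\sigma_h$ by a moduli stack of lattices in \'etale $\varphi$-modules. Resolutions of this kind are due to Kisin \cite{KiFF}; ours is modelled on the structure theorem of \cite{GLS1}, \cite{GLS2} and is close to that of Bartlett \cite{Ba}. As in Pappas--Rapoport \cite{PR}, we study the fibres on the Bruhat--Tits tree, where Frobenius expands distances. The strings that emerge are the patterns already met in \cite{GLS1} and \cite{KS}. We find the scheme structure of each fibre and the class of its normal bundle. The multiplicity is then the degree of a Segre class, so no equations for the component are needed.

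Section 2 recalls the results we use and defines the resolution. Section 3 determines its fibres for unramified $K$. Theorem \ref{main} and Corollary \ref{ss} are proved in Section 4, and Theorem \ref{mainram} in Section 5.

\section{Preparations on \'etale $\varphi$-modules}

\subsection{The components $\cZ_h$}\label{recall}

Let $A$ be an $\F$-algebra, and let $\varphi$ be the continuous $A$-linear endomorphism of $A(\!(u)\!)$ with $\varphi(u)=u^p$. An \'etale $\varphi$-module of rank two over $A$ is a family $M=(M_i)_{i\in\Z/f}$ of projective $A(\!(u)\!)$-modules of rank two, with semilinear maps $\varphi:M_{i-1}\to M_i$ inducing isomorphisms $\varphi^*M_{i-1}\cong M_i$. Let $\cR$ be their moduli stack.

We write $M(\brho)$ for the module attached contravariantly to $\brho|_{G_{K_\infty}}$. In rank one, the module with $\varphi(x_{i-1})\in\F^\times u^{r_i}x_i$ corresponds to a character equal to $\prod_i\omega_i^{r_i}$ on inertia.

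\begin{theorem}[Caraiani--Emerton--Gee--Savitt, \cite{CEGS1}, \cite{CEGS2}]\label{CEGS}
Let $h\ne\underline p$. There is a closed substack $\cZ_h\subset\cR$ which is algebraic, of finite type, reduced and irreducible of dimension $ef$, and whose $\F$-points are the $M(\brho)$ with $\mu_{\sigma_h}(\brho)\ne0$. For such $\brho$,
\[\mu_{\sigma_h}(\brho)=\mult(\cZ_h,M(\brho)).\]
\end{theorem}

The cited papers use covariant functors and modules with tame descent data. Duality and Galois descent identify their ambient stack with $\cR$. The displayed equality is the numerical form of their identity of cycles.

\begin{theorem}[Gee--Liu--Savitt, \cite{GLS1}, \cite{GLS2}]\label{GLS}
If $\mu_{\sigma_h}(\brho)\ne0$, the modules $M(\brho)_i$ have bases $(v_i,w_i)$ such that
\[(\varphi(v_{i-1}),\varphi(w_{i-1}))=(v_i,w_i)\,N_i\diag(1,u^{h_i}),\]
with $N_i$ as in (\ref{presentation}).
\end{theorem}

Indeed, $\brho$ then has a crystalline lift with Hodge--Tate weights $\{0,h_i\}$ at one embedding above each $\kappa_i$ and $\{0,1\}$ at the others. One reduces modulo $\varpi$ the description of its Kisin module in \cite[Theorem 2.4.1]{GLS2}.

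\subsection{The stack $\cY_h$}

An \emph{edge} in $M_i$ is a pair of $A[[u]]$-lattices $\fM\subset\fM^+\subset u^{-1}\fM$ such that both quotients are invertible $A$-modules. Locally on $A$ it has an \emph{adapted basis} $(v,w)$, meaning that $\fM=\langle v,w\rangle$ and $\fM^+=\langle v,u^{-1}w\rangle$.

For a lattice $\fM\subset M_{i-1}$, let $\Phi(\fM)\subset M_i$ be the lattice spanned by $\varphi(\fM)$. For an edge in $M_{i-1}$ and an integer $0\le t\le p$, put
\[\Phi_t(\fM,\fM^+)=\Phi(\fM)+u^{p-t}\Phi(\fM^+)=\langle\varphi(v),u^{-t}\varphi(w)\rangle.\]
Let $\cY_h$ classify \'etale $\varphi$-modules $M$ with an edge $(\fM_i,\fM_i^+)$ in each $M_i$ such that, for all $i$,
\begin{equation}\label{defY}
\fW_i:=\Phi_{h_i}(\fM_{i-1},\fM_{i-1}^+)\subset\fM_i\qquad\text{and}\qquad\det\fW_i=u^{e-1}\det\fM_i.
\end{equation}
In adapted bases this says that the partial Frobenius matrices have the form (\ref{presentation}). If $e=1$, it says that $\fW_i=\fM_i$. On $\cY_h$ we have the line bundles
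\[\cT_i=\Hom(\fM_i^+/\fM_i,\ u^{-1}\fM_i/\fM_i^+).\]
Let $\cN$ be the scheme of matrices $N\in\mathrm M_2(A[[u]])$ with $\det N\in u^{e-1}A[[u]]^\times$. For $n\ge e$, let $\cN_n$ be its analogue modulo $u^n$.

\begin{proposition}\label{Y}
(i) $\cY_h$ is an irreducible algebraic stack of finite type and dimension $ef$, and the forgetful map $\pi:\cY_h\to\cR$ is representable and projective.

(ii) For large $n$, the stack $\cY_h$ at the point given by $(N_i)$ is smoothly equivalent to $\cN_n^f$ at $(N_i\bmod u^n)$.

(iii) If $e=1$, then $\cY_h$ is smooth, and its tangent complex has class $\sum_i[\cT_i]$ in $K$-theory.

(iv) If $h\ne\underline p$, the image of $\pi$, with its reduced structure, is $\cZ_h$.
\end{proposition}

\begin{proof}
Let $\cC$ be the stack of families of lattices with $u^{p+e-1}\fM_i\subset\Phi(\fM_{i-1})\subset\fM_i$. It is algebraic of finite type and projective over $\cR$ by \cite{PR}, and its scheme-theoretic image in $\cR$ is algebraic of finite type by \cite{EG1}. The choice of the $\fM_i^+$ is a $(\PP^1)^f$-bundle over $\cC$, in which (\ref{defY}) is a closed condition. Hence $\pi$ is projective.

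Let $L^+(A)=\GL_2(A[[u]])$. Let $L_n\subset L^+$ be the kernel of reduction modulo $u^n$, and let $B\subset L^+$ be the subgroup of matrices which are lower triangular modulo $u$. Adapted bases form a $B$-torsor. So $\cY_h=[\cN^f/B^f]$, where $(P_i)$ acts by
\begin{equation}\label{action}
N_i\longmapsto P_i^{-1}N_i\cdot\Lambda_i\varphi(P_{i-1})\Lambda_i^{-1},\qquad\Lambda_i=\diag(1,u^{h_i}).
\end{equation}
If $n$ is large, conjugation by $N_i\Lambda_i$ takes $\varphi(L_m)$ into $L_{m+1}$ for every $m\ge n$. By successive approximation, $L_n^f$ then acts freely, with the same orbits as for left translation; this is the argument of \cite[\S2]{PR}. Thus
\[\cY_h=[(L_n\backslash\cN)^f/(B/L_n)^f].\]
The scheme $L_n\backslash\cN$ is an $L^+/L_n$-torsor over $L^+\backslash\cN$. The underlying variety of $L^+\backslash\cN$ is the Schubert variety of the coweight $(e-1,0)$, which is irreducible of dimension $e-1$. Since $B$ has codimension one in $L^+$, we get (i).

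As $u^{e-1}N^{-1}$ is integral, the coset $L_nN$ only depends on $N$ modulo $u^{n+e-1}$. The resulting map $\cN_{n+e-1}\to L_n\backslash\cN$ is an affine space bundle, which gives (ii).

If $e=1$, then $L_n\backslash\cN$ is the smooth group $L^+/L_n$, and (\ref{action}) is a combination of left and right translations. After trivializing by right translation, the tangent bundle of the $i$-th factor is $\mathrm{Lie}(L^+/L_n)$ with the adjoint action of $P_i$. Subtracting $\mathrm{Lie}(B/L_n)$ leaves $\mathrm{Lie}\,L^+/\mathrm{Lie}\,B$, which is $\cT_i$. This proves (iii).

Finally, the image of $\pi$ is closed and irreducible of dimension at most $ef$. It contains $\cZ_h$ by Theorem \ref{GLS}, and $\dim\cZ_h=ef$. This proves (iv).
\end{proof}

\subsection{Frobenius on the tree}\label{tree}

Fix $M\in\cR(\F)$, and let $F$ be the scheme-theoretic fibre of $\pi$ over $M$. It is a projective $\F$-scheme. We record one tool for its points and one for its tangent vectors.

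Consider the Bruhat--Tits tree of $M_i$ as a metric space, with edges of length one. An edge in our sense gives an edge of the tree, oriented from $\fM$ to $\fM^+$. The map $\Phi$ extends to a map from the tree of $M_{i-1}$ to that of $M_i$ which multiplies all distances by $p$. This can be checked in an apartment, since any two points lie in one. The vertex $\fW_i$ is the image of the point at distance $h_i/p$ from $\fM_{i-1}$ on the edge $(\fM_{i-1},\fM_{i-1}^+)$.

\begin{lemma}\label{distance}
Let $y,y'\in F(\F)$, and mark the lattices of $y'$ with a prime. Let $d_i$ be the distance from $\fM_i$ to $\fM'_i$, and $c_i$ the distance from $\fW_i$ to $\fW'_i$.

(i) We have $\det\fM_i=\det\fM_i'$. In particular $d_i$ is even, and $d_i=0$ only if $\fM_i=\fM_i'$.

(ii) If $d_{i-1}=0$, then $c_i=0$ when the two edges in $M_{i-1}$ agree, and $c_i=2h_i$ otherwise.

(iii) If $d_{i-1}\ge2$, then $c_i=pd_{i-1}-2h_i$ when the two edges in $M_{i-1}$ point towards each other, and $c_i\ge pd_{i-1}$ otherwise.
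\end{lemma}

\begin{proof}
Write $\det\fM_i'=u^{m_i}\det\fM_i$. By (\ref{defY}) we have $m_i=pm_{i-1}$ for all $i\in\Z/f$, so $m_i=0$. Parts (ii) and (iii) follow from the description of $\fW_i$ above.
\end{proof}

Every first order deformation of an edge is obtained by applying $1+\varepsilon\xi$ for some $\xi\in\End(M_i)$. It is trivial exactly when $\xi$ preserves both lattices. An endomorphism $\xi$ of $M_{i-1}$ induces an endomorphism $\Phi\xi$ of $M_i\cong\varphi^*M_{i-1}$, and if the edge in $M_{i-1}$ is moved by $\xi$, then $\fW_i$ is moved by $\Phi\xi$. If $\xi=\smatr\alpha\beta\gamma\delta$ in an adapted basis $(v,w)$, then in the basis $(\varphi(v),u^{-h_i}\varphi(w))$ of $\fW_i$ we have
\begin{equation}\label{Phixi}
\Phi\xi=\matr{\varphi(\alpha)}{u^{-h_i}\varphi(\beta)}{u^{h_i}\varphi(\gamma)}{\varphi(\delta)}.
\end{equation}
The \emph{pole order} of $\xi$ on a lattice $\fM$ is the least $n\ge0$ with $u^n\xi\fM\subset\fM$. By (\ref{Phixi}), if $\xi$ has pole order $n\ge1$ on $\fM_{i-1}$, then $\Phi\xi$ has pole order at least $pn-h_i$ on $\fW_i$.

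\section{The fibres of the resolution}\label{fibres}

In this section $e=1$, so that $\fW_i=\fM_i$. We fix $M$ such that $F$ is non-empty.

An index $i$ is \emph{aligned} at a point of $\cY_h$ if one of the following holds:
\begin{enumerate}
\item[-] $h_i=1$ and $\fM_i^+=u^{-1}\Phi(\fM_{i-1})$;
\item[-] $h_i=p-1$ and $\fM_i^+=\Phi(\fM_{i-1}^+)$.
\end{enumerate}
The columns of $N_i$ express $\varphi(v_{i-1})$ and $u^{-h_i}\varphi(w_{i-1})$ in the basis $(v_i,w_i)$. So the two equalities of lattices say respectively that $(N_i)_{11}\equiv0$ and that $(N_i)_{12}\equiv0$ modulo $u$. Hence a string $\{a,\dots,b\}$ satisfies (\ref{active}) at a point exactly when $a,\dots,b-1$ are aligned there. We then call it active at that point.

\subsection{Points and tangent vectors}

\begin{lemma}\label{points}
Let $y\ne y'$ be two points of $F(\F)$.

(i) If $h=\underline{p-1}$, all indices are aligned at both points, and $\fM_i^+=\fM_i'^+$ for all $i$.

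(ii) If $h\neq\underline{p-1}$, each index at which the edges of $y$ and $y'$ differ belongs to $\{a-1,\dots,b-1\}$ for some string $\{a,\dots,b\}$ which is active at both points.
\end{lemma}

\begin{proof}
We apply Lemma \ref{distance}, in which now $c_i=d_i$. The maximum $d$ of the $d_i$ satisfies $d\ge pd-2p$, so $d\le3$. As the $d_i$ are even, they are $0$ or $2$. This leaves four possibilities for each $i$:
\begin{enumerate}
\item[(a)] $(d_{i-1},d_i)=(0,0)$, and the edges in $M_{i-1}$ agree;
\item[(b)] $(d_{i-1},d_i)=(0,2)$ and $h_i=1$;
\item[(c)] $(d_{i-1},d_i)=(2,2)$ and $h_i=p-1$;
\item[(d)] $(d_{i-1},d_i)=(2,0)$ and $h_i=p$.
\end{enumerate}
Moreover, whenever $d_i=2$, the two edges in $M_i$ point towards each other, so both end at the midpoint of $\fM_i$ and $\fM_i'$. This midpoint is the class of $\Phi(\fM_{i-1})$ in case (b), and of $\Phi(\fM_{i-1}^+)$ in case (c). Thus $i$ is aligned at both points.

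The set $\{i:d_i=2\}$ is non-empty, since $y\ne y'$. If $h=\underline{p-1}$, cases (b) and (d) do not occur, so this set is all of $\Z/f$. Otherwise it is a proper subset, and its maximal intervals have the form $\{a,\dots,b-1\}$ for strings $\{a,\dots,b\}$. The lemma follows.
\end{proof}

\begin{lemma}\label{poles}
Let $y\in F(\F)$, with adapted bases. Let $\xi_i\in\End(M_i)$ be such that $\Phi\xi_{i-1}-\xi_i$ has pole order at most $1$ on $\fM_i$ for all $i$. Then, modulo endomorphisms preserving $\fM_i$ and $\fM_i^+$,
\[\xi_i\equiv\matr0{\beta_i}{u^{-1}\gamma_i}0,\qquad\beta_i,\gamma_i\in\F.\]
Here $\beta_i=0$ unless $h_{i+1}=1$, and $\gamma_i=0$ unless $h_{i+1}\in\{p-1,p\}$.
\end{lemma}

\begin{proof}
Let $n$ be the largest pole order of the $\xi_i$. If $n\ge2$, every $\Phi\xi_i$ has pole order at most $n$, while one of them has pole order at least $pn-p>n$. So $n\le1$, and every $\Phi\xi_i$ has pole order at most $1$.

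By (\ref{Phixi}), the entries $\alpha,\beta,\delta$ of $\xi_i$ are then integral, and $\beta(0)=0$ unless $h_{i+1}=1$. Also $\gamma$ has at most a simple pole, and it has none unless $p-h_{i+1}\le1$. The endomorphisms preserving both lattices are the integral matrices with $\beta(0)=0$.
\end{proof}

\begin{lemma}\label{tangent}
Let $y\in F(\F)$. If $h\ne\underline{p-1}$, then $\dim T_yF$ is at most the number of strings active at $y$. If $h=\underline{p-1}$ and $T_yF\ne0$, all indices are aligned at $y$.
\end{lemma}

\begin{proof}
A tangent vector is given by $(\xi_i)$ such that $\Phi\xi_{i-1}-\xi_i$ preserves $\fM_i$. We take $\xi_i$ of the form in Lemma \ref{poles} and compare the polar parts of $\xi_i$ and $\Phi\xi_{i-1}$. By (\ref{Phixi}), we have $\gamma_i\ne0$ if and only if
\[(h_i=1\text{ and }\beta_{i-1}\ne0)\qquad\text{or}\qquad(h_i=p-1\text{ and }\gamma_{i-1}\ne0).\]
If $\gamma_i\neq 0$, then
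\[\fM_i^+=\fM_i+\xi_i\fM_i=\fM_i+(\Phi\xi_{i-1})\fM_i.\]
The last lattice is $u^{-1}\Phi(\fM_{i-1})$ in the first case and $\Phi(\fM_{i-1}^+)$ in the second. So $i$ is aligned.

If $h=\underline{p-1}$, all $\beta_i$ vanish, and the $\gamma_i$ are all zero or all non-zero. This gives the second assertion. If $h\ne\underline{p-1}$, the maximal intervals of $\{i:\gamma_i\ne0\}$ have the form $\{a,\dots,b-1\}$ for active strings $\{a,\dots,b\}$ with $\beta_{a-1}\ne0$. Also $\beta_i\ne0$ implies $\gamma_{i+1}\ne0$. Hence the linear forms $\beta_{a-1}$, one for each active string, have no common non-trivial zero on $T_yF$.
\end{proof}

\subsection{The scheme structure}

\begin{proposition}\label{F1}
Assume $h\ne\underline{p-1}$. The set $\mathcal A$ of active strings is the same at all points of $F$, and there is an isomorphism of schemes
\[F\cong\prod_{S\in\mathcal A}\PP^1.\]
Write $\cO_S(n)$ for the pullback of $\cO(n)$ from the factor indexed by $S$. For $S=\{a,\dots,b\}\in\mathcal A$ we have
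\[\cT_{a-1}|_F\cong\cO_S(2),\qquad \cT_i|_F\cong\cO_S(-2)\quad(i=a,\dots,b-1).\]
The remaining $\cT_i$ are trivial on $F$.
\end{proposition}

\begin{proof}
Fix $y\in F(\F)$, and let $\mathcal A$ be the set of strings active at $y$. For $S=\{a,\dots,b\}\in\mathcal A$, define
\[\fN_a=u^{-1}\Phi(\fM_{a-1}),\qquad\fN_i=\Phi(\fN_{i-1})\quad(i=a+1,\dots,b).\]
At $y$ we have $\fM_i^+=\fN_i$ for $i=a,\dots,b-1$. Since $h_b=p$, we also have $\fM_b=\fN_b$.

Keep these lattices and $\fM_{a-1}$ fixed, and let $\fM_{a-1}^+$ vary in $\PP(u^{-1}\fM_{a-1}/\fM_{a-1})\cong\PP^1$. Define successively
\[\fM_a=\Phi_1(\fM_{a-1},\fM_{a-1}^+),\qquad\fM_i=\Phi_{p-1}(\fM_{i-1},\fN_{i-1})\quad(i=a+1,\dots,b-1).\]
Each of these $\fM_i$ has colength one in $\fN_i$. The line $\fM_i/u\fN_i$ is the image of the line $\fM_{a-1}^+/\fM_{a-1}$ under a fixed linear isomorphism $u^{-1}\fM_{a-1}/\fM_{a-1}\cong\fN_i/u\fN_i$, because $\varphi$ is linear over the coefficients. As $\Phi_p(\fM_{b-1},\fN_{b-1})=\fN_b$, we obtain a family of points of $F$.

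Only the edges of index $a-1,\dots,b-1$ have moved, and these sets of indices are disjoint for distinct strings. So we may perform the construction for all $S\in\mathcal A$ at once. This gives a closed immersion $\iota_y:(\PP^1)^{\mathcal A}\to F$. The strings in $\mathcal A$ are active along its image, and $\iota_y$ is surjective by Lemma \ref{points}(ii). Since $y$ was arbitrary, $\mathcal A$ does not depend on $y$. Lemma \ref{tangent} now shows that $F$ is smooth, so $\iota_y$ is an isomorphism.

The bundle $\cT_{a-1}$ is the tangent bundle of the factor $\PP^1$. For $i=a,\dots,b-1$ we have
\[\cT_i\cong\Hom(\fN_i/\fM_i,\fM_i/u\fN_i)=\Hom(\cO_S(1),\cO_S(-1)).\]
All other edges are constant on $F$.
\end{proof}

We call $M$ \emph{unramified} if it has lattices $\fN_i$ with $\Phi(\fN_{i-1})=\fN_i$ for all $i$. This happens exactly when the corresponding representation of $G_{K_\infty}$ is unramified. In that case $\varphi^f$ induces an automorphism $g$ of $\fN_0/u\fN_0$, which is scalar exactly when the representation is.

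\begin{proposition}\label{F2}
Assume $h=\underline{p-1}$. If $M$ is not unramified, $F$ is a reduced point. If $M$ is unramified, $F$ is the scheme of fixed points of $g$ on $\PP(\fN_0/u\fN_0)$. If moreover $g$ is scalar, then $\cT_i|_F\cong\cO(-2)$ for all $i$.
\end{proposition}

\begin{proof}
Suppose $F$ is not a reduced point. By Lemmas \ref{points} and \ref{tangent}, it has a point at which all indices are aligned. The lattices $\fM_i^+$ of this point show that $M$ is unramified.

Now let $M$ be unramified, and let $F_0\subset F$ be the closed subscheme where $\fM_i^+=\fN_i$ for all $i$. An edge ending in $\fN_i$ is the same as a line $\ell_i=\fM_i/u\fN_i$ in $\fN_i/u\fN_i$, and (\ref{defY}) becomes $\varphi(\ell_{i-1})=\ell_i$. So $F_0$ is the fixed scheme of $g$. It is non-empty, and by Lemma \ref{points}(i) it has the same $\F$-points as $F$.

To see that $F_0=F$, we show by induction on the length that $F(A)=F_0(A)$ for every Artinian local $\F$-algebra $A$ with residue field $\F$. Let $\varepsilon\in A$ span a one-dimensional proper ideal, and let $y\in F(A)$ lie in $F_0$ modulo $\varepsilon$. Lift the lines $\ell_i$ from $A/\varepsilon$ to $A$ arbitrarily. This gives edges ending in $\fN_i\otimes A$, and the edges of $y$ are obtained from them by applying automorphisms $1+\varepsilon\xi_i$.

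The lattices defined by $\varphi(\ell_{i-1})$ and by $\ell_i$ differ by a first order motion of $\fM_i$ inside $\fN_i$. Such a motion is given by an endomorphism of pole order at most $1$ on $\fM_i$. As $y\in F(A)$, it follows that $\Phi\xi_{i-1}-\xi_i$ has pole order at most $1$. Lemma \ref{poles} applies, with all $\beta_i=0$, and shows that $\xi_i$ preserves $\fN_i$. Thus $y\in F_0(A)$.

The bundles $\cT_i$ are computed as in Proposition \ref{F1}.
\end{proof}

\section{Proof of the multiplicity formula}

We continue to assume that $e=1$.

\subsection{The non-Steinberg weights}\label{nonSt}

\begin{proposition}\label{segre}
Let $h\ne\underline p$, let $M\in\cZ_h(\F)$, and let $F$ be the fibre of $\pi$ over $M$. If $F$ is smooth, then
\[\mult(\cZ_h,M)=\int_F c(T_F)\prod_ic(\cT_i)^{-1}.\]
If $F$ is finite of length two, then $\mult(\cZ_h,M)=2$.
\end{proposition}

\begin{proof}
By Proposition \ref{Y}, the stack $\cY_h$ is smooth and irreducible, and $\pi$ factors through a projective surjection $\cY_h\to\cZ_h$. The locus where no index is aligned is open and non-empty, as it is defined by the non-vanishing modulo $u$ of certain entries of the $N_i$. By Lemmas \ref{points} and \ref{tangent}, a fibre meeting this locus is a reduced point. Since $\cZ_h$ is reduced, $\pi$ is an isomorphism over a dense open substack.

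Choose a smooth map $V\to\cZ_h$ from an equidimensional scheme of finite type, with a point $x\in V(\F)$ above $M$. Put $Y=\cY_h\times_{\cZ_h}V$. Then $Y$ is smooth, $Y\to V$ is projective and birational, and its fibre over $x$ is $F$. The multiplicity of $V$ at $x$ is the degree of the Segre class $s(\{x\},V)$, and Segre classes are compatible with proper birational pushforward \cite[\S\S4.2--4.3]{Fu}. Hence
\[\mult(\cZ_h,M)=\int s(F,Y).\]
If $F$ is smooth or of length two, it is regularly embedded in $Y$, so that $s(F,Y)=c(N_{F/Y})^{-1}\cap[F]$. In the second case this class has degree $2$.

In the first case, note that the relative tangent bundle of $Y\to\cY_h$ is pulled back from $V$, so it is trivial on $F$. By Proposition \ref{Y}(iii), the class of $N_{F/Y}$ is therefore $\sum_i[\cT_i]-[T_F]$ up to a trivial bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i), (ii)]
Put $M=M(\brho)$. By Theorem \ref{CEGS}, we have to compute $\mult(\cZ_h,M)$.

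Assume $h\ne\underline{p-1}$. Any choice of matrices (\ref{presentation}) defines a point of $F$, so the set $\mathcal A$ of active strings is independent of the choice by Proposition \ref{F1}. Put $t_S=c_1(\cO_S(1))$, so that $t_S^2=0$. In the formula of Proposition \ref{segre}, the bundles $\cT_{a-1}$ cancel $T_F$. What remains is
\[\int_F\prod_{S\in\mathcal A}(1-2t_S)^{-(|S|-1)}=\prod_{S\in\mathcal A}2(|S|-1).\]

Assume $h=\underline{p-1}$. Since $K^{\rm ur}$ contains no primitive $p$-th root of unity, $K_\infty K^{\rm ur}/K^{\rm ur}$ has no non-trivial Galois subextension. So $M$ is unramified if and only if $\brho$ is. By Proposition \ref{F2}, the fibre $F$ is a reduced point if $\brho$ is ramified, and it has length two if $\brho$ is unramified and not scalar. The multiplicities are then $1$ and $2$. If $\brho$ is unramified and scalar, then $F=\PP^1$, and with $t=c_1(\cO(1))$ we get
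\[\int_{\PP^1}(1+2t)(1-2t)^{-f}=2f+2.\qedhere\]
\end{proof}

\subsection{The Steinberg weight}\label{St}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $R^{\rm st}$ and $R^{\rm cr}$ be the framed semi-stable and crystalline deformation rings of $\brho$ with all Hodge--Tate weights $\{0,1\}$. By (\ref{BM}) and its semi-stable analogue \cite[\S8.6]{EG2},
\[\mult(R^{\rm cr}/\varpi)=\mu_{\sigma_{\underline1}}(\brho),\qquad\mult(R^{\rm st}/\varpi)=\mu_{\sigma_{\underline p}}(\brho).\]
Multiplicity modulo $\varpi$ is additive over irreducible components. So the difference of these two numbers is $\mult(R'/\varpi)$, where $R'$ is the quotient of $R^{\rm st}$ defining the closure of the non-crystalline points.

The non-crystalline points have the form $\smatr{\chi\epsilon}*0\chi$ with $\chi$ unramified. Thus $R'=0$ unless $\brho$ is as in the statement. Suppose that it is. We recall the argument of \cite[\S3.2]{KW}. As $\omega$ is ramified, the invariant line of a lift of this form is unique, so these lifts form a closed subfunctor of the functor of all lifts. By Kummer theory, $H^1(G_K,A(1))$ is the tensor product of $A$ with the $p$-adic completion of $K^\times$. Hence cocycles lift along surjections of coefficient rings, and the subfunctor is formally smooth. Its points in characteristic zero are semi-stable, and the general one is not crystalline. So it is represented by $R'$, and $\mult(R'/\varpi)=1$.
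\end{proof}

\begin{remark}
For $K=\Qp$ there are no strings. Part (ii) recovers the value $4$ of \cite{Sa}. For $\brho=1\oplus\omega$, parts (i) and (iii) give multiplicity $1$ for the trivial weight and $2$ for the Steinberg weight, in agreement with the cycles found in \cite{HT}.
\end{remark}

\subsection{Semisimple representations}\label{semisimple}

\begin{proof}[Proof of Corollary \ref{ss}]
(i) Suppose $\brho$ is split. Then $M(\brho)_i$ has a basis $x_i,y_i$ such that, up to non-zero constants,
\[(\varphi(x_{i-1}),\varphi(y_{i-1}))=\begin{cases}(u^{h_i}x_i,\ y_i)&\text{if }i\in J,\\ (x_i,\ u^{h_i}y_i)&\text{if }i\notin J.\end{cases}\]
Take $(v_{i-1},w_{i-1})$ to be $(y_{i-1},x_{i-1})$ if $i\in J$, and $(x_{i-1},y_{i-1})$ otherwise. Then $N_i$ is antidiagonal if exactly one of $i,i+1$ lies in $J$, and diagonal otherwise.

Suppose $\brho$ is irreducible. Then $M(\brho)$ has a basis $(x_j)_{j\in\Z/2f}$, where $x_j$ and $x_{j+f}$ span $M(\brho)_j$. Up to non-zero constants, $\varphi(x_{j-1})$ is $u^{h_j}x_j$ for $j\in J$ and $x_j$ for $j\notin J$. Take $(v_{j-1},w_{j-1})=(x_{j-1+f},x_{j-1})$ for $j\in J$. The same description of $N_i$ holds, for either lift of $i$ to $\Z/2f$.

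In both cases, (\ref{active}) says that $N_a$ is antidiagonal and that $N_{a+1},\dots,N_{b-1}$ are diagonal. This is the stated condition on $J\cap S$.

(ii) Let $\brho$ be irreducible. By Theorem \ref{main}, a multiplicity larger than $1$ can only come from an active string. There are no strings if $f=1$. If $f=2$, we may assume $(h_0,h_1)=(1,p)$. The string is active only for $J=\{0,3\}$ or $\{1,2\}$. For these $J$, both characters in (\ref{inertia}) equal $\omega'_0\omega'_2=\omega_0$, which contradicts irreducibility.

Now let $2\le s\le f-1$. Choose $h$ so that $\{0,\dots,s-1\}$ is a string and $h_i=1$ for $s\le i\le f-1$. There is no other string. Put
\[J=\{0\}\cup\{s,\dots,f-1\}\cup\{f+1,\dots,f+s-1\}.\]
Then $\prod_{j\in J}(\omega'_j)^{h_j}=\omega_0\prod_{j=s}^{f-1}\omega'_j$. Comparing $p$-adic digits, we see that this character differs from its $p^f$-th power. So it defines an irreducible $\brho$ as in (\ref{inertia}). By (i) the string is active, and $\mu_{\sigma_h}(\brho)=2(s-1)$.
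\end{proof}

\section{Ramified fields}\label{ramified}

We now allow any $e$, and assume that $e\le h_i\le p-1-e$ for all $i$. Here the fibres of $\pi$ contribute nothing, and the multiplicity comes from the singularities of $\cY_h$.

\begin{lemma}\label{immersion}
The map $\pi:\cY_h\to\cR$ is a closed immersion.
\end{lemma}

\begin{proof}
As $\pi$ is projective, it is enough to show that each non-empty fibre $F$ is a reduced point.

Take two points of $F$, with the notation of Lemma \ref{distance}. The distance from $\fW_i$ to $\fM_i$ is at most $e-1$, so $c_i\le d_i+2(e-1)$. If the maximum $d$ of the $d_i$ were at least $2$, we would get $(p-1)d\le2(h_i+e-1)\le2(p-2)$ for some $i$, which is absurd. So all $d_i$ vanish. Then $c_i\le2(e-1)<2h_i$, and the two points have the same edges.

Let $(\xi_i)$ be a tangent vector to $F$, and let $n$ be the largest pole order of the $\xi_i$ on the $\fM_i$. The inclusion $\fW_i\subset\fM_i$ persists to first order, so $(\Phi\xi_{i-1}-\xi_i)\fW_i\subset\fM_i$. Since $u^{e-1}\fM_i\subset\fW_i$, the pole order of $\Phi\xi_{i-1}$ on $\fW_i$ is at most $n+e-1$. If $n\ge1$, this gives $(p-1)n\le h_i+e-1\le p-2$ for some $i$, which is absurd. So $n=0$. As $h_i>e-1$, formula (\ref{Phixi}) shows that the upper right entry of each $\xi_{i-1}$ is divisible by $u$. Thus every $\xi_i$ preserves its edge, and the tangent vector is zero.
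\end{proof}

\begin{lemma}\label{schubert}
Let $N\in\cN(\F)$, and let $u^b$ be the largest power of $u$ dividing $N$. For $n\ge e$, the multiplicity of $\cN_n$ at $N$ is $2^b$.
\end{lemma}

\begin{proof}
After multiplying on both sides by invertible matrices, we may assume that $N=\diag(u^a,u^b)$, with $a\ge b$ and $a+b=e-1$. Write a nearby matrix as $\smatr{u^a+\alpha}\beta\gamma{u^b+\delta}$, and use the coefficients of $\alpha,\beta,\gamma,\delta$ as coordinates. Near $N$, the scheme $\cN_n$ is cut out by the coefficients of $u^0,\dots,u^{a+b-1}$ in
\[u^b\alpha+u^a\delta+\alpha\delta-\beta\gamma.\]
The last $a$ of these equations have independent linear terms, which express that $\alpha\equiv-u^{a-b}\delta\pmod{u^a}$. The first $b$ are quadrics. On the linear space just described, they become
\begin{equation}\label{quadrics}
\beta\gamma+u^{a-b}\delta^2\equiv0\pmod{u^b}.
\end{equation}

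We claim that the cone (\ref{quadrics}) has codimension $b$. It is enough to check this after intersecting with the linear space $\delta=0$. There the cone is the union, over $0\le j\le b$, of the linear spaces $\{u^j\mid\beta,\ u^{b-j}\mid\gamma\}$, each of codimension $b$.

So the initial forms of our $a+b$ equations are a regular sequence. They therefore define the tangent cone, whose degree is the product $2^b$ of their degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainram}]
By Proposition \ref{Y}(ii) and Lemma \ref{schubert}, the multiplicity of $\cY_h$ at the point given by $(N_i)$ is $2^{\sum b_i}$. The proof of that lemma also shows that $\cY_h$ is smooth where all $b_i$ vanish. Being irreducible, $\cY_h$ is generically reduced, so it has the same multiplicities as its reduced substack. The latter is $\cZ_h$, by Lemma \ref{immersion} and Proposition \ref{Y}(iv). We conclude by Theorem \ref{CEGS}.
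\end{proof}

\begin{remark}
Suppose that $\brho$ is split and $\mu_{\sigma_h}(\brho)\ne0$. By \cite{GLS2}, there are $J\subset\Z/f$ and integers $0\le n_i\le e-1$ such that $\brho|_{I_K}$ is the sum of
\[\prod_{i\in J}\omega_i^{h_i}\prod_i\omega_i^{n_i}\qquad\text{and}\qquad\prod_{i\notin J}\omega_i^{h_i}\prod_i\omega_i^{e-1-n_i}.\]
As in \S\ref{semisimple}, we may take $N_i$ to be a monomial matrix whose non-zero entries have valuations $n_i$ and $e-1-n_i$. Theorem \ref{mainram} then reads
\[\mu_{\sigma_h}(\brho)=\prod_i2^{\min(n_i,\,e-1-n_i)}.\]
\end{remark}

\end{document}
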